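\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thm-restate}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\bO}{\breve{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathbf{I}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\md}{\mathbf{D}}
\newcommand{\mx}{\mathbf{X}}
\newcommand{\my}{\mathbf{Y}}
\newcommand{\mv}{\mathbf{V}}
\newcommand{\mc}{\mathbf{C}}
\newcommand{\lap}{\mathbf{L}}
\newcommand{\alla}{\mathcal{A}}
\newcommand{\tmv}{\mathcal{T}_{\mathrm{mv}}}
\newcommand{\normop}[1]{\lVert #1\rVert_{\mathrm{op}}}
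\newcommand{\normf}[1]{\lVert #1\rVert_{\mathrm{F}}}
\newcommand{\inprod}[2]{\langle #1,#2\rangle}

\title{Linear-Sized Sparsifiers via a Lazy Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every graph with $n$ vertices and $m$ edges has an $\eps$-spectral sparsifier with $O(n\eps^{-2})$ edges. Jambulapati, Reis and Tian \cite{JRT24} showed how to find one in time $m\log^4(m)\log(\frac1\eps)\cdot\eps^{-3.5}$, up to $\log\log$ factors. Their proof, and the more elementary one of Vaughn \cite{Vau26}, first shows that a good partial coloring exists and then approximates one by convex optimization.

We give a short proof in which the existence argument is itself the fast algorithm. Each edge weight takes a simple random walk, and sits out a step whenever one shared Gaussian vector has too much energy on that edge. The analysis bounds the expectation of one polynomial and applies Markov's inequality. A Laplacian solver is the only outside result used. The proof also improves the dependence on $\eps$ to $\eps^{-2}$, and a small variation removes that dependence at the cost of one logarithm.
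\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

Thinning a large object by independent sampling typically wastes a logarithmic factor, and discrepancy theory offers ways to recover it. Spectral sparsification is a central example. Given a graph $G$ with $n$ vertices and $m$ edges, we want a reweighted subgraph $H$ with few edges whose Laplacian satisfies $(1-\eps)\lap_G\preceq\lap_H\preceq(1+\eps)\lap_G$. Sampling by effective resistances keeps $O(n\log n\cdot\eps^{-2})$ edges \cite{SS11}, whereas \emph{linear-sized} sparsifiers, with $O(n\eps^{-2})$ edges, always exist \cite{BSS14}. Reis and Rothvoss \cite{RR20} derived the latter fact from a \emph{partial coloring} theorem: there is $x\in[-1,1]^m$ with $\Omega(m)$ entries equal to $-1$, such that multiplying the weight of each edge $e$ by $1+x_e$ causes relative error $O(\sqrt{n/m})$.

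Reaching linear size in near-linear time has required much more machinery. Lee and Sun \cite{LS17} did so by selecting batches of edges with a semidefinite program. Jambulapati, Reis and Tian \cite{JRT24} obtained a faster algorithm by partial coloring. They combine a Gaussian measure lower bound, proved using $M$-ellipsoids, with a binary search over regularized problems, a solver for box-spectraplex games, and a recursion on nearly deleted edges.

The simplest proof we know of is the recent one of Vaughn \cite{Vau26}, which needs no convex geometry. It uses a barrier argument, McDiarmid's inequality and a union bound to show that a randomly tilted objective has a descent direction whenever few coordinates are frozen. It then runs sign descent on that objective, maintains the gradient with a dyadic multilevel estimator, and proves a tail bound for the accumulated estimation error.

In all three works, the argument that a good update exists is too slow to execute, so an optimization algorithm must be designed and analyzed as well. Our aim is to remove this second stage.

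\subsection{Our results}\label{ssec:results}

\paragraph{Partial coloring framework.} We show that a lazy random walk with independent signs (Algorithm~\ref{alg:walk}) produces the partial colorings of \cite{RR20}. The walk solves no optimization problem and estimates no gradient. Its coordinates land exactly on $\pm1$, so it needs no rounding.

\paragraph{Linear-sized sparsifiers.} Iterating the walk gives our main result. Here $\bO$ hides factors polynomial in $\log\log m$; other notation is in Section~\ref{sec:prelims}.

\begin{restatable}{theorem}{restatemain}\label{thm:main}
Let $G=(V,E,w_G)$ have $n$ vertices and $m$ edges, and let $\eps\in(0,1)$. A randomized algorithm with worst-case runtime $\bO(m\log^4(m)\cdot\eps^{-2})$ outputs $w\in\R^E_{\ge0}$ with $\nnz(w)=O(n\eps^{-2})$ which, with high probability in $n$, satisfies
\[(1-\eps)\lap_G\preceq\sum_{e\in E}w_eb_eb_e^\top\preceq(1+\eps)\lap_G.\]
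\end{restatable}

This implies Theorem~1 of \cite{JRT24}, which has $\log(\frac1\eps)\cdot\eps^{-3.5}$ in place of $\eps^{-2}$. The complete proof is in Sections~\ref{sec:framework} and~\ref{sec:bss}. It uses no concentration inequality beyond Markov's, and it cites only the Laplacian solver also used in \cite{JRT24}. For comparison, the runtime in \cite{Vau26} is $\bO((m\log^2n+n\log^3n)\cdot\eps^{-3})$, which is better than ours in logarithmic factors and worse in $\eps$.

\paragraph{Extensions.} Section~\ref{sec:ext}, which is not needed for Theorem~\ref{thm:main}, combines the walk with standard tools. It recovers the result of \cite{JRT24} on isotropic matrix sums (Theorem~\ref{thm:matrix}), and it proves the following.

\begin{restatable}{theorem}{restatefree}\label{thm:free}
The guarantees of Theorem~\ref{thm:main} can also be achieved in time $\bO(m\log^5(m))$, for every $\eps\in(0,1)$.
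\end{restatable}

We know of no earlier near-linear time construction of linear-sized sparsifiers without a polynomial dependence on $\frac1\eps$. We do not treat the other applications in \cite{JRT24}, namely ultrasparsifiers, degree-preserving sparsifiers and Spencer's theorem.

\subsection{Technical overview}\label{ssec:overview}

\paragraph{Pausing coordinates.} Let $\mx$ be a rescaling of the error $\sum_ix_i\ma_i$, where $\ma_i\succeq0$ and $\sum_i\ma_i\preceq\id$. Consider the barrier $\Tr\mathbf R$ of \cite{BSS14}, where $\mathbf R=(\id-\mx)^{-1}$. To second order, a small random step in $x_i$ raises its expectation by at most a multiple of $\inprod{\ma_i}{\mathbf R}\inprod{\ma_i}{\mathbf R^2}$. Call the first factor the \emph{score} of $i$, and pause the few coordinates whose score is far above average. The remaining increase is a small multiple of $\Tr\mathbf R^2$, which can be cancelled by giving the error slightly more room. This mechanism underlies \cite{RR20}. It is slow because an eigenvalue may come very close to the pole of $\mathbf R$, forcing tiny steps.

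\paragraph{A barrier without a pole.} We replace the barrier by a weighted geometric series $\sum_{j\le p}c_j\Tr\mx^{2j}$, truncated at $p=\Theta(\log n)$. The last term still controls $\normop\mx$. The second-order term still factors into a score and a quantity that rescaling cancels (Lemma~\ref{lem:factor}). Since the degree is only $2p$, the second-order estimate now holds at \emph{every} $\mx$, for steps of norm up to about $\frac1p$ (Lemma~\ref{lem:taylor}). For constant $\eps$ the walk therefore needs only $O(\log^2n)$ steps.

\paragraph{One probe per step.} Scores need not be computed accurately. It is enough that a coordinate of score $s$ moves with probability $O(\theta/s)$ and pauses with probability at most $s/\theta$, for a threshold $\theta$. Testing against a single Gaussian vector achieves both (Lemma~\ref{lem:probe}). We choose the weights $c_j$ so that this vector takes only $O(\log p)$ matrix-vector products to sample.

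\subsection{Related work}\label{ssec:related}

\paragraph{Algorithmic discrepancy theory.} Coloring by a random walk, with $\E\|x\|_2^2$ as the measure of progress, goes back to \cite{Ban10,LM15}. From \cite{RR20} we take the reduction of sparsification to partial coloring and the idea of holding high-score coordinates fixed. That idea also appears in the deterministic walk of \cite{LWZ25}, and in the existence lemma of \cite{Vau26}, which accepts or skips independent signs one at a time. Like us, \cite{Vau26} walks on a grid and uses a trace power of logarithmic degree. Both \cite{JRT24} and \cite{Vau26} save time by allowing some phases more error than they need, as we do. Lemma~\ref{lem:taylor} is a self-concordance estimate in the spirit of \cite{Bac10}. Our contribution is the truncated potential and the one-probe pausing rule, which together make the walk itself fast.

\paragraph{Spectral sparsification.} Changing the potential of \cite{BSS14} to gain speed is the approach of \cite{ALO15,LS17}. Measuring all edges at once by passing random vectors through a Laplacian solver is due to \cite{SS11}. Other recent proofs that linear-sized sparsifiers exist appear in \cite{RR26,Fri26}. For directed singular-value sparsifiers with $O(n\log n\cdot\eps^{-2})$ arcs, \cite{Ana26} obtains near-linear time with no polynomial dependence on $\frac1\eps$.

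\section{Preliminaries}\label{sec:prelims}

\paragraph{General notation.} We write $[m]=\{1,\dots,m\}$, $\one$ for the all-ones vector, and $\nnz(w)$ for the number of nonzero entries of $w$. Exponents range over nonnegative integers. An event holds with high probability in $n$ if it fails with probability at most $n^{-c}$, where the constant $c$ may be chosen freely. Real arithmetic and Gaussian samples have unit cost. A \emph{standard complex Gaussian} vector has independent entries whose real and imaginary parts are independent $\mathcal N(0,\frac12)$ variables. Its law is unitarily invariant, and the squared modulus of each entry is exponential with mean $1$.

\paragraph{Matrices.} We use the Loewner order $\preceq$, the inner product $\inprod\mx\my=\Tr(\mx^\top\my)$, and the Frobenius and operator norms $\normf\cdot$ and $\normop\cdot$. For real symmetric $d\times d$ matrices $\ma_1,\dots,\ma_m$, let $\alla(x):=\sum_ix_i\ma_i$. We let $\tmv\ge m+d$ bound the time needed to compute $\alla(x)z$ and all the numbers $z^*\ma_iz$, given $x\in\R^m$ and $z\in\mathbb C^d$.

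\paragraph{Graphs.} Graphs are undirected, with arbitrary positive weights $w_G$. Parallel edges may be merged, so we assume $m\le n^2$. The signed incidence vector of an edge $e$ is $b_e$. The Laplacian is $\lap_G=\sum_e[w_G]_eb_eb_e^\top$, and $\lap_G^\dagger$ is its pseudoinverse.

\section{Partial coloring framework}\label{sec:framework}

This section describes the walk and proves that it finds a partial coloring (Proposition~\ref{prop:color}). Section~\ref{ssec:potential} gives two deterministic estimates for the potential, and Section~\ref{ssec:walk} applies them. Throughout, fix $\rho\in(0,1]$ and positive semidefinite $d\times d$ matrices $\ma_1,\dots,\ma_m$ with
\begin{equation}\label{eq:assume}
\alla(\one)\preceq\id,\qquad \Tr\alla(\one)\le\rho^2m.
\end{equation}
Also fix an integer $q\ge1$, and set
\[p:=2^q,\qquad K:=\lceil p/\rho\rceil,\qquad T:=8K^2,\qquad \theta:=24\rho^2,\qquad u_t:=100\rho\,(1+\tfrac1T)^t.\]

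\begin{algorithm}[H]
\DontPrintSemicolon
\caption{Lazy random walk}\label{alg:walk}
$x_0\gets0\in\R^m$\;
\For{$t=1,\dots,T$}{
$\my_t\gets\alla(x_{t-1})/u_t$, represented implicitly\;
$z\gets\sum_{b=0}^q(\sqrt2\,\my_t)^bg_b$, for fresh independent standard complex Gaussians $g_b\in\mathbb C^d$\;
$S_t\gets\{i\in[m]: |[x_{t-1}]_i|<1\text{ and }z^*\ma_iz\le\theta\}$\;
form $x_t$ from $x_{t-1}$ by adding $\sigma_i/K$ to each coordinate $i\in S_t$, for fresh independent uniform signs $\sigma_i$\;
}
\Return $x_T$
\end{algorithm}

\medskip
Coordinates are multiples of $\frac1K$ and stop on reaching $\pm1$, so every $x_t$ lies in $[-1,1]^m$.

\subsection{A polynomial potential}\label{ssec:potential}

Let $c_j:=\min(2^j,p)$. These weights satisfy
\begin{equation}\label{eq:weights}
c_{a+b}\le c_ac_b,\qquad c_{j+1}\le2c_j,\qquad c_j\ge j+1\ \text{ for }j<p.
\end{equation}
For symmetric $\mx$, define
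\[\Phi(\mx):=\sum_{j=0}^p\Phi_j(\mx),\qquad\text{where }\Phi_0(\mx):=\rho^2m\text{ and }\Phi_j(\mx):=c_j\Tr\mx^{2j}\text{ for }j\ge1.\]
Each $\Phi_j$ is nonnegative and homogeneous of degree $2j$, and \eqref{eq:assume} gives
\begin{equation}\label{eq:sum}
\sum_{i\in[m]}c_j\inprod{\ma_i}{\mx^{2j}}\le\Phi_j(\mx)\qquad\text{for }0\le j\le p.
\end{equation}
We measure the curvature of $\Phi$ by the following quadratic form in $\md$:
\[Q(\mx,\md):=\sum_{j<p}(j+1)c_j\sum_{a+b=j}\normf{\mx^a\md\mx^b}^2.\]

\begin{lemma}\label{lem:taylor}
If $\my,\md$ are symmetric and $\normop\md\le\frac1{15p}$, then
\[\Phi(\my+\md)\le\Phi(\my)+\inprod{\nabla\Phi(\my)}\md+8Q(\my,\md).\]
\end{lemma}
\begin{proof}
Let $\mx=\my+r\md$ for $r\in[0,1]$, and let primes denote derivatives in $r$. Write $Q=Q(\mx,\md)$ and
\[N_{a,b}:=\normf{\mx^a\md\mx^b}^2=\Tr(\mx^{2a}\md\mx^{2b}\md),\qquad h_j:=\sum_{a+b=j}N_{a,b}.\]
We show that $\Phi(\mx)''\le8Q$ and $Q'\le\frac35Q$. The second bound gives $Q\le e^{3/5}Q(\my,\md)\le2Q(\my,\md)$ on $[0,1]$, and then the first bound and Taylor's theorem prove the lemma.

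For the first bound, the product rule gives
\[(\Tr\mx^{2j+2})''=2(j+1)\sum_{k+l=2j}\Tr(\mx^k\md\mx^l\md).\]
The terms with $k,l$ even sum to $h_j$. The term with $(k,l)=(2a+1,2b+1)$ equals
\[\inprod{\mx^{a+1}\md\mx^b}{\mx^a\md\mx^{b+1}}\le\tfrac12(N_{a+1,b}+N_{a,b+1}),\]
so the odd terms sum to at most $h_j$. Hence $\Phi(\mx)''\le\sum_{j<p}4(j+1)c_{j+1}h_j\le8Q$.

For the second bound, $h_0'=0$, and for $j\ge1$,
\[h_j'=2\sum_{k+l+2b=2j-1}\Tr(\mx^k\md\mx^l\md\mx^{2b}\md).\]
In each term at most one of the three exponents is $j$ or more. Rotating the trace to put the largest exponent in the middle, the term takes the following form for some $a,b<j$:
\[\Tr\big((\mx^a\md\mx^{j-a})(\mx^{j-1-b}\md\mx^b)\,\md\big)\le\tfrac12\normop\md\,(N_{a,j-a}+N_{j-1-b,b}),\]
where the inequality is Cauchy--Schwarz. Each pair $(a,b)$ arises from at most three terms, so summing over $a,b<j$ gives $h_j'\le3j\normop\md(h_j+h_{j-1})$. Therefore, using $c_j\le2c_{j-1}$,
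\[Q'\le3\normop\md\sum_{j=1}^{p-1}j(j+1)c_j(h_j+h_{j-1})\le3\normop\md\,(pQ+2pQ)\le\tfrac35Q.\qedhere\]
\end{proof}

Next we show that $Q$ factors in a positive semidefinite direction $\ma$. One factor is the \emph{score}
\[s(\my,\ma):=\sum_{b=0}^qc_b\inprod\ma{\my^{2b}},\]
which involves only low powers of $\my$.

\begin{lemma}\label{lem:factor}
If $\my$ is symmetric and $\ma\succeq0$, then
\[Q(\my,\ma)\le2\,s(\my,\ma)\sum_{a<p}(2a+1)c_a\inprod\ma{\my^{2a}}.\]
\end{lemma}
\begin{proof}
Let $\mu_a:=\inprod\ma{\my^{2a}}=\normf{\my^a\ma^{1/2}}^2$ and $\nu_a:=(2a+1)c_a\mu_a$. Since $\normf{\my^a\ma\my^b}^2\le\mu_a\mu_b$,
\[Q(\my,\ma)\le2\sum_{j<p}\ \sum_{b\le j/2}(j+1)c_j\,\mu_{j-b}\,\mu_b.\]
Fix $j$, and note that $j+1\le2(j-b)+1$ whenever $b\le j/2$. By \eqref{eq:weights}, a term with $b<q$ is at most $\nu_{j-b}\cdot c_b\mu_b$.

Now consider the terms with $q\le b\le j/2$, if there are any. The $\mu_a$ are the moments of a nonnegative measure on the eigenvalues of $\my^2$, so they are log-convex in $a$ by H\"older's inequality. Thus $\mu_{j-b}\mu_b\le\mu_{j-q}\mu_q$. There are at most $j-q+1\le c_{j-q}$ such terms, and $c_j=c_q$, so together they contribute at most $\nu_{j-q}\cdot c_q\mu_q$.

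As $j$ varies, each product $\nu_a\cdot c_b\mu_b$ with $a<p$ and $b\le q$ is used at most once. The sum of all these products is $s(\my,\ma)\sum_{a<p}\nu_a$.
\end{proof}

\subsection{Analysis of the walk}\label{ssec:walk}

We begin by relating the test in Algorithm~\ref{alg:walk} to the score.

\begin{lemma}\label{lem:probe}
Condition on the steps before step $t$, and let $s_i:=s(\my_t,\ma_i)$. In step $t$, every $i\in[m]$ satisfies
\[\Pr[z^*\ma_iz>\theta]\le s_i/\theta\qquad\text{and}\qquad s_i\Pr[z^*\ma_iz\le\theta]\le3\theta.\]
\end{lemma}
\begin{proof}
The vector $z$ is distributed as $\boldsymbol\Sigma^{1/2}g$, where $\boldsymbol\Sigma=\sum_{b\le q}c_b\my_t^{2b}$ and $g$ is a standard complex Gaussian. So $z^*\ma_iz$ is a sum of independent exponential variables whose means $\lambda_k\ge0$ are the eigenvalues of $\boldsymbol\Sigma^{1/2}\ma_i\boldsymbol\Sigma^{1/2}$. These sum to $s_i$, and Markov's inequality gives the first claim. It also gives the second, since
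\[\Pr[z^*\ma_iz\le\theta]\le\E\exp\Big(1-\frac{z^*\ma_iz}\theta\Big)=\frac e{\prod_k(1+\lambda_k/\theta)}\le\frac3{1+s_i/\theta}.\qedhere\]
\end{proof}

The three lemmas combine to show that the growth of $u_t$ pays for the random steps.

\begin{lemma}\label{lem:potential}
Let $\mx_t:=\alla(x_t)/u_t$. Then $\E\,\Phi(\mx_t)\le e\rho^2m$ for all $0\le t\le T$.
\end{lemma}
\begin{proof}
Condition on the steps before step $t\ge1$. We have
\[\mx_{t-1}=(1+\tfrac1T)\my_t\quad\text{and}\quad\mx_t=\my_t+\md_t,\qquad\text{where }\md_t:=\frac1{Ku_t}\sum_{i\in S_t}\sigma_i\ma_i.\]
The signed sum lies between $-\alla(\one)$ and $\alla(\one)$, so $\normop{\md_t}\le\frac1{Ku_t}\le\frac1{100p}$ and Lemma~\ref{lem:taylor} applies. The signs are independent of each other and of $S_t$, so averaging over them removes the linear term and the cross terms of $Q$. Using Lemma~\ref{lem:factor}, Lemma~\ref{lem:probe} and \eqref{eq:sum} for the second line,
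\begin{align*}
\E\,\Phi(\mx_t)&\le\Phi(\my_t)+\frac8{K^2u_t^2}\sum_{i\in[m]}\Pr[i\in S_t]\,Q(\my_t,\ma_i)\\
&\le\Phi(\my_t)+\frac{48\theta}{K^2u_t^2}\sum_{a<p}(2a+1)\Phi_a(\my_t).
\end{align*}
Our parameters give $\frac{48\theta}{K^2u_t^2}\le\frac{1152}{10^4K^2}\le\frac1T$. By Bernoulli's inequality and homogeneity,
\[\E\,\Phi(\mx_t)\le\sum_{a=0}^p\Big(1+\frac{2a+1}T\Big)\Phi_a(\my_t)\le\sum_{a=0}^p\Big(1+\frac1T\Big)^{2a+1}\Phi_a(\my_t)=\Big(1+\frac1T\Big)\Phi(\mx_{t-1}).\]
The claim follows by induction, as $\Phi(\mx_0)=\rho^2m$ and $(1+\frac1T)^T\le e$.
\end{proof}

This one bound controls both the error of the walk and the number of pauses.

\begin{proposition}\label{prop:color}
Under \eqref{eq:assume}, Algorithm~\ref{alg:walk} takes time $O(\tmv\cdot qp^2\rho^{-2})$, and its output $x\in[-1,1]^m$ has the following properties.
\begin{enumerate}
\item With probability at least $1-3m\cdot4^{-p}$, we have $\normop{\alla(x)}\le600\rho$.
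\item With probability at least $\frac12$, at least $\frac m2$ coordinates of $x$ equal $\pm1$.
\end{enumerate}
\end{proposition}
\begin{proof}
There are $O(p^2\rho^{-2})$ steps, and each takes time $O(q\tmv)$ if $z$ is computed by Horner's rule.

Since $u_T\le300\rho$, the event $\normop{\alla(x_T)}>600\rho$ forces $\normop{\mx_T}>2$, and hence $\Phi(\mx_T)>4^p$. The first property follows from Lemma~\ref{lem:potential} and Markov's inequality.

For the second, let $F_t$ be the set of $i$ with $z^*\ma_iz>\theta$ in step $t$. By Lemma~\ref{lem:probe}, \eqref{eq:sum} and Lemma~\ref{lem:potential},
\begin{equation}\label{eq:pause}
\E|F_t|\le\frac{\E\,\Phi(\my_t)}\theta\le\frac{\E\,\Phi(\mx_{t-1})}\theta\le\frac{em}{24}\le\frac m8.
\end{equation}
Because $x_t$ is a martingale, $\sum_t\E|S_t|=K^2\,\E\|x_T\|_2^2\le K^2m=\frac{Tm}8$. A coordinate that does not end at $\pm1$ belongs to $S_t\cup F_t$ for every $t$. The expected number of such coordinates is therefore at most $\frac1T\sum_t\E(|S_t|+|F_t|)\le\frac m4$, and Markov's inequality finishes the proof.
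\end{proof}

\section{Linear-sized sparsifiers}\label{sec:bss}

In this section we deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:color}, following the reduction of \cite{RR20} and normalizing the edges as in \cite{SS11,JRT24}. We need a constant-accuracy Laplacian solver.

\begin{proposition}[\cite{KMP11}; see also Section~2 of \cite{KLP16}]\label{prop:solver}
Let $G$ have $n$ vertices and $m\ge n$ edges. In time $\bO(m\log n)$ one can construct a symmetric linear operator $\mathbf P$, which can be applied in time $\bO(m\log n)$, such that $\frac12\lap_G^\dagger\preceq\mathbf P\preceq\lap_G^\dagger$ with high probability in $n$.
\end{proposition}

The next lemma deletes a quarter of the edges.

\begin{lemma}\label{lem:phase}
Let $G$ have $n$ vertices and $m$ edges, and let $\sqrt{n/m}\le\rho\le1$. In time $\bO(m\log^4(n)\cdot\rho^{-2})$, an algorithm either reports failure or returns a reweighted subgraph $H$ with at most $\frac34m$ edges. With high probability in $n$, it returns $H$ with
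\[(1-2400\rho)\lap_G\preceq\lap_H\preceq(1+2400\rho)\lap_G.\]
\end{lemma}
\begin{proof}
Let $\mc$ have rows $\sqrt{[w_G]_e}\,b_e^\top$, so that $\lap_G=\mc^\top\mc$, and let $\mv:=\mc\mathbf P\mc^\top$ with $\mathbf P$ from Proposition~\ref{prop:solver}. Then $\frac12\boldsymbol\Pi\preceq\mv\preceq\boldsymbol\Pi$, where $\boldsymbol\Pi=\mc\lap_G^\dagger\mc^\top$ is the orthogonal projection onto the range of $\mc$ and has rank at most $n$. Let $\ma_e:=v_ev_e^\top$, where $v_e$ is column $e$ of $\mv$. Then
\[\alla(x)=\mv\operatorname{diag}(x)\mv\qquad\text{and}\qquad z^*\ma_ez=|[\mv z]_e|^2.\]
So $\tmv=\bO(m\log n)$, and $\alla(\one)=\mv^2$ satisfies \eqref{eq:assume}.

Choose $q$ so that $p=\Theta(\log n)$ with a large enough constant, and run Algorithm~\ref{alg:walk} independently $p$ times. This takes time $O(\tmv\cdot qp^3\rho^{-2})$, as claimed. Take an output $x$ with at least $\frac m2$ coordinates at $\pm1$, and report failure if there is none. By Proposition~\ref{prop:color}, except with probability $2^{-p}+3pm\cdot4^{-p}$, such an output exists and all $p$ outputs satisfy $\normop{\alla(x)}\le600\rho$.

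Negating $x$ if necessary, at least $\frac m4$ of its coordinates equal $-1$. Give each edge $e$ the weight $(1+x_e)[w_G]_e$ in $H$. For any $f\in\R^V$ we can write $\mc f=\mv y$ with $\|y\|_2\le2\|\mc f\|_2$, so
\[|f^\top(\lap_H-\lap_G)f|=|y^\top\alla(x)y|\le600\rho\cdot4\|\mc f\|_2^2=2400\rho\,f^\top\lap_Gf.\qedhere\]
\end{proof}

It remains to iterate, with tolerances that make both the errors and the runtimes summable.

\restatemain*
\begin{proof}
Let $\eta:=10^{-6}\eps$ and $G_0:=G$, and let $m_k$ be the number of edges of $G_k$. While $m_k>n\eta^{-2}$, obtain $G_{k+1}$ by applying Lemma~\ref{lem:phase} to $G_k$ with
\[\rho_k:=\max\Big\{\sqrt{n/m_k},\ \eta\,(m_k/m)^{1/4}\Big\}\le\eta.\]
Output the weights of the last graph, or $w=0$ if a phase reports failure. In either case $\nnz(w)\le n\eta^{-2}$. Since $m_{k+1}\le\frac34m_k$, there are $O(\log n)$ phases, and with high probability in $n$ the guarantee of Lemma~\ref{lem:phase} holds in all of them.

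Both terms in $\rho_k$ are at most $\eta$. The first increases at least geometrically in $k$, and the second decreases at least geometrically, so
\[\sum_k\rho_k\le\frac\eta{1-(3/4)^{1/2}}+\frac\eta{1-(3/4)^{1/4}}\le22\eta.\]
Thus $\sum_k2400\rho_k\le\frac\eps2$. This gives $\prod_k(1-2400\rho_k)\ge1-\eps$ and $\prod_k(1+2400\rho_k)\le e^{\eps/2}\le1+\eps$, which is the spectral guarantee. Finally,
\[\sum_km_k\rho_k^{-2}\le\eta^{-2}\sum_k\sqrt{m\,m_k}=O(m\eps^{-2}),\]
and $n<m$ if any phase is run, so the runtime follows from Lemma~\ref{lem:phase}.
\end{proof}

\section{Extensions}\label{sec:ext}

This section records two further consequences of the walk. They use the following standard tools.

\begin{fact}\label{fact:tools}
Let $\ma_1,\dots,\ma_m\succeq0$ be $d\times d$ matrices.
\begin{enumerate}
\item[(a)] \textup{\cite{AT11}} In time $O(\tmv\log m)$ one can compute numbers $\ell_i$ such that, with high probability in $m$, $\Tr\ma_i\le\ell_i\le2\Tr\ma_i$ for all $i$.
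\item[(b)] \textup{\cite{Tro12}} If $\sum_i\ma_i^2\preceq\rho^2\id$ and the $\sigma_i$ are independent uniform signs, then $\Pr[\normop{\sum_i\sigma_i\ma_i}\ge r\rho]\le2de^{-r^2/2}$ for all $r\ge0$.
\item[(c)] \textup{\cite{Tro12}} Let $\alla(\one)=\id$ and $\eta\in(0,1)$, and draw $i$ with probability $\pi_i$ proportional to the $\ell_i$ in (a). The average of $O(d\log(2d)\cdot\eta^{-2})$ independent copies of $\ma_i/\pi_i$ is within $\eta$ of $\id$ in operator norm with probability at least $0.9$.
\item[(d)] \textup{\cite{KW92}} For a symmetric $d\times d$ matrix $\mx$, a number between $\normop\mx$ and $2\normop\mx$ can be computed with probability $1-\delta$ from $O(\log\frac{2d}\delta)$ matrix-vector products.
\end{enumerate}
\end{fact}

\subsection{Removing the dependence on accuracy}

We used $K\ge p/\rho$ only to ensure $\normop{\md_t}\le\frac1{15p}$ for every choice of signs. If all the $\ma_i$ have small trace, then random signs meet this bound with a $K$ that does not depend on $\rho$.

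\restatefree*
\begin{proof}
We modify Lemma~\ref{lem:phase}, for $m\ge4n$ and $\rho:=2\sqrt{n/m}$. Compute the $\ell_e$ of Fact~\ref{fact:tools}(a), and let $U:=\{e:\ell_e\le\rho^2\}$. Since $\sum_e\ell_e\le2n$, we have $|U|\ge\frac m2$; report failure otherwise. The matrices indexed by $U$ satisfy \eqref{eq:assume} with $|U|$ in place of $m$, and also $\ma_e^2\preceq\rho^2\ma_e$. Run Algorithm~\ref{alg:walk} on them with $K:=\lceil p^{3/2}\rceil$ and $T:=8K^2$, leaving the other edges unchanged.

Let $\chi_t$ be the indicator that $\md_1,\dots,\md_t$ all have norm at most $\frac1{15p}$. As $\frac{Ku_t}{15p}\ge6\sqrt p\,\rho$, Fact~\ref{fact:tools}(b) gives $\beta:=\Pr[\chi_T=0]\le2mTe^{-18p}$. For large enough $p=\Theta(\log n)$, this is below both $\frac1{100}$ and any given inverse power of $n$.

Now repeat the proof of Lemma~\ref{lem:potential} for $\chi_t\Phi(\mx_t)$. The linear term still has mean zero, because $\chi_t$ is unchanged when all signs in step $t$ are negated. The other terms are nonnegative, so in them we may replace $\chi_t$ by $\chi_{t-1}$. Hence $\E[\chi_t\Phi(\mx_t)]\le e\rho^2|U|$. In Proposition~\ref{prop:color}, the failure probability of the first property grows by at most $\beta$. The bound \eqref{eq:pause} becomes $(\frac e{24}+\beta)|U|\le\frac18|U|$, so the second property is unchanged.

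A phase, consisting of $p$ runs, now takes time $O(\tmv\cdot qp^4)=\bO(m\log^5n)$. It deletes at least $\frac m8$ edges with relative error $2400\rho$. Iterate as in Theorem~\ref{thm:main}, with $\rho_k:=2\sqrt{n/m_k}$. Then $\sum_k\rho_k\le2\eta/(1-\sqrt{7/8})\le31\eta$, so again $\sum_k2400\rho_k\le\frac\eps2$. The runtime follows from $\sum_km_k\le8m$.
\end{proof}

\subsection{Isotropic matrix sums}

Finally, we recover Theorem~5 of \cite{JRT24}, with $\eps^{-2}$ in place of $\eps^{-3.5}$.

\begin{theorem}\label{thm:matrix}
Let $\eps,\delta\in(0,1)$, and let $\ma_1,\dots,\ma_m\succeq0$ be $n\times n$ matrices with $\alla(\one)=\id$. In time $O(\tmv\cdot\log(m)\log^2(\frac m\delta)(\log\log m)^5\cdot\eps^{-2})$ one can compute $w\in\R^m_{\ge0}$ with $\nnz(w)=O(n\eps^{-2})$ such that $\normop{\alla(w)-\id}\le\eps$ with probability at least $1-\delta$.
\end{theorem}
\begin{proof}
Let $\eta:=10^{-6}\eps$, and assume $m>n\eta^{-2}$, as otherwise $w=\one$ works. It suffices to reach error $\frac\eps2$ with probability $\frac12$ in time $O(\tmv\log^2(m)(\log\log m)^5\eps^{-2})$. We can then make $O(\log\frac2\delta)$ independent attempts, estimate their errors by Fact~\ref{fact:tools}(d), and keep the one with the smallest estimate.

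An attempt first uses Fact~\ref{fact:tools}(a) and (c) to find weights $w$ with error $\eta$ and support size $O(n\log(2n)\cdot\eta^{-2})$. From there, $J=O(\log\log m)$ phases, each deleting a quarter of the support, suffice to reach size $n\eta^{-2}$, where we stop. In a phase with support size $m_k$, apply Proposition~\ref{prop:color} to the matrices $\frac12w_i\ma_i$ on the support, with $\rho_k:=\max\{\sqrt{n/m_k},\eta/J\}$ and $p=\Theta(\log m)$. Make $O(J)$ runs, choose $x$ as in Lemma~\ref{lem:phase}, and update $w_i\gets(1+x_i)w_i$. If no run qualifies, the attempt returns $0$. For suitable constants, all steps of the attempt succeed together with probability at least $\frac12$.

In that case phase $k$ adds error at most $1200\rho_k$, and $\sum_k\rho_k\le9\eta$. So the error stays below $\frac\eps2$, which also maintains \eqref{eq:assume} inductively. There are $O(J^2)$ runs, each taking time $O(\tmv\cdot qp^2J^2\eta^{-2})$.
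\end{proof}

\end{document}
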